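# Sub-Logarithmic and Constant-Factor Approximations for Directed Steiner Tree in Planar Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Given a digraph with costs, a root $r$ and $k$ terminals, Directed Steiner Tree (DST) asks for a cheapest subgraph in which $r$ reaches every terminal. Friggstad and Mousavi [14] gave a polynomial-time $O(\log k)$-approximation for planar digraphs, and their separator recursion underlies much of the later work on planar directed network design. We develop a different approach, which does not pay at every level of a recursion. It gives the following deterministic polynomial-time algorithms, for both edge and vertex costs.

- An $O((\log\log k)^2)$-approximation for DST in planar digraphs.
- A constant-factor approximation for DST in planar acyclic digraphs.
- For instances with $R$ roots, ratios of $O(R+(\log\log k)^2)$ and $O(R)$, respectively.

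The main tool is a dynamic program that builds the two sides of a path independently. Winding numbers show that every terminal it misses is enclosed between two copies of a path, and the start of these copies is cheaply reachable from every feasible solution.

## 1 Introduction

We study how much planarity helps in rooted directed network design. In undirected planar graphs, Steiner Tree has a PTAS [5]. Its node-weighted version, which is as hard as Set Cover in general graphs, has a constant-factor approximation [11]. Much less is known for digraphs.

**Directed Steiner Tree (DST):** We are given a digraph $G=(V,E)$ with non-negative costs on its arcs or vertices, a root $r$, and a set $S\subseteq V\setminus\{r\}$ of $k$ terminals. We seek a subgraph of minimum cost containing a directed path from $r$ to each terminal.

In general digraphs the best known polynomial-time ratio is $O(k^\varepsilon)$ [6], and the problem is hard to approximate within $\Omega(\log^{2-\varepsilon}k)$ [16]. Acyclicity does not help there, since a layering construction turns any instance into a DAG.

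For planar digraphs, Friggstad and Mousavi [14] obtained an $O(\log k)$-approximation by recursively buying shortest path separators [22]. Chekuri, Jain, Kulkarni, Zheng and Zhu [9] turned this recursion into a tree embedding, applied it to group, covering and polymatroid requirements, and bounded the integrality gap of the cut LP. To our knowledge, $O(\log k)$ has remained the best polynomial-time ratio for planar DST, even in planar DAGs. The logarithm is built into the method, because each level of separators may cost as much as the optimum. This raises two questions.

- *Does planar DST have a polynomial-time $o(\log k)$-approximation, so that it is easier than Set Cover?*
- *Does it have a constant-factor approximation?*

### 1.1 Results

We answer the first question with an exponentially smaller ratio, and the second for acyclic digraphs. All algorithms are deterministic and allow costs on both arcs and vertices.

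**Theorem 1.** *There is a polynomial-time $O((\log\log k)^2)$-approximation for DST in planar digraphs.*

**Theorem 2.** *For every fixed $\varepsilon>0$ there is a polynomial-time $(128+\varepsilon)$-approximation for DST in planar DAGs.*

**Multi-root versions:** With roots $r_1,\dots,r_R$, each terminal must be reachable from some root. Merging the roots may destroy planarity. Ratios of $O(R+\log k)$ and $O(\log^2k)$ were obtained in [14] and [9].

**Theorem 3.** *Multi-rooted DST has a polynomial-time $O(R+(\log\log k)^2)$-approximation in planar digraphs and an $O(R)$-approximation in planar DAGs.*

**Remark.** We do not obtain a constant ratio for all planar digraphs, and our analysis gives no bound on the integrality gap. The exponent of the running time is a large absolute constant. The group version cannot have comparable ratios, since the hardness in [16] holds on trees.

### 1.2 Overview of Ideas

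A dynamic program can avoid paying at every level by using the optimum's own paths as separators. However, such a path has no short description. We therefore record only its endpoints and a cost budget, and let the subproblems on its two sides each build their own copy. This doubles its cost once. The two copies may differ, and terminals between them may be missed. We call the two copies a *lens*.

The start of a lens can be made easy to reach. Follow a path of the optimum until, for the first time, another equally cheap walk to the current vertex $y$ winds differently around some terminal. Before $y$, the choice of copy does not matter. At $y$ we have two cheap walks that surround a terminal. Every feasible solution meets one of them and can follow it to $y$.

This suggests a local-ratio step. If the interiors of all lenses are cheap, we finish them recursively at geometrically decreasing cost. Otherwise some interior is expensive enough to pay for its lens, and we move into it. Eventually we find a lens that can be bought and completely served for a constant times what the optimum spends inside it. We then replace its terminals by the single vertex $y$. In a DAG the optimum never needs this interior again, because a path through it to $y$ would close a cycle.

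In a general digraph the optimum may need the interior again, but only along a directed cycle. When cycles have been charged more than their cost, we make them free. A dyadic schedule for doing so loses two factors of $\log\log k$.

### 1.3 More on related work

**Planar directed network design:** Constant ratios were known for quasi-bipartite instances [15] and for the rectilinear Steiner arborescence problem [21], which is DST on a directed grid and also has a PTAS [18]. The separator approach has been extended to Directed Steiner Forest [7] and to length-constrained problems [8, 17].

**Techniques:** Dynamic programming over regions of bounded complexity follows Mitchell [20] and Adamaszek and Wiese [1]. Our cuts adapt shortest path separators [22] and resemble the Voronoi separators of Marx and Pilipczuk [19]. Biedl et al. [4] use winding numbers to analyze a dynamic program for geometric enclosure problems. Cutting off a region that pays for its boundary is in the spirit of local ratio [2] and of the strip decomposition used in [5]. Section 5 uses the roundtrip metric [10], and spends accumulated charges much as prize-collecting clustering does [3].

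### 1.4 Preliminaries

Subdividing arcs preserves planarity and acyclicity, so we assume that the costs $c$ are on vertices. We may take $c=0$ on $S\cup\{r\}$. We say that $v$ *reaches $w$ in* a vertex set $A$ if $G[A]$ has a directed $v$–$w$ path. Let $T^*$ be the vertex set of an optimal tree, $\mathrm{OPT}=c(T^*)$ and $n=|V|$. We assume $k\ge4$, since a constant number of terminals can be handled exactly by the Dreyfus–Wagner recursion [12].

We also assume that costs are polynomially bounded integers. To arrange this, guess the largest cost $\Delta$ in $T^*$, delete costlier vertices, and round costs down to multiples of $\varepsilon\Delta/n$. The additive loss is at most $\varepsilon\,\mathrm{OPT}$.

**Graph notation.** Fix a simple plane triangulation $\hat G$ on $V$ that contains the underlying undirected graph of $G$ and has $r$ on its outer face. The added edges carry no arcs. We write $N(A)$ for the set of vertices outside $A$ with a $\hat G$-neighbor in $A$.

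The algorithm maintains integer *prices* $0\le p\le c$. The price of a walk is the sum of the prices of its vertices after the first, with multiplicity. The algorithm also maintains a set of *active terminals*. Each is reachable from $r$ and has a *size*. Ties in size are broken by a fixed order on $V$.

**Fences and pockets.** A *fence* is a connected subgraph $K$ of $\hat G$. Its *pocket* $I(K)$ is the set of vertices lying strictly inside bounded faces of $K$. As an exception, the *root fence* consists of $r$ alone and has pocket $V\setminus\{r\}$. In all cases $r\notin I(K)$ and $N(I(K))\subseteq V(K)$. Moreover,

$$V(K')\subseteq I(K)\quad\Longrightarrow\quad I(K')\subsetneq I(K).\tag{1}$$

This is clear for the root fence. For any other fence, $K$ together with its unbounded face is connected and avoids $K'$, so it lies in the unbounded face of $K'$.

Suppose $I(K)$ contains an active terminal.

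- The largest active terminal in $I(K)$ is the *dominant* terminal $t_K$. The others are the *targets*.
- The *sources* are $V(K)\cup\{t_K\}$.
- The digraph $G_K$ consists of the arcs with head in $I(K)\setminus\{t_K\}$.

A set $F\subseteq I(K)\setminus\{t_K\}$ is *rooted* if each of its vertices is reachable from a source through $F$. A *$K$-solution* is a rooted set containing all targets, and $\mathrm{opt}(K)$ is the least price of a $K$-solution.

**Lenses.** A *lens* of length $\lambda$ with *apex* $y$ is a fence formed by two directed walks from $y$ to a common end, each of price at most $\lambda$. It comes with a *funnel*, which consists of two directed walks from a common start to $y$, not both trivial, each of price at most $\lambda$. We require that, for some active terminal $t$, every $r$–$t$ path meets the funnel.

*Buying* a lens means buying the vertices after the first on all four walks. These include $y$ and have total price at most $4\lambda$.

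## 2 Partial Solutions via Winding Numbers

**Theorem 4.** *Given a fence $K$ whose pocket contains an active terminal, we can compute in polynomial time an integer $z\le6\,\mathrm{opt}(K)$, a rooted set $F_0$, and lenses $K_i$ of lengths $\lambda_i$ with the following properties.*

1. ***Cost:*** *$p(F_0)\le z$ and $\sum_i\lambda_i\le z/2$.*
2. ***Lenses are reached:*** *$V(K_i)\subseteq F_0$ for all $i$.*
3. ***Coverage:*** *every target lies in $F_0$ or in some $I(K_i)$.*

**Winding vectors.** Let $T_0$ be a spanning tree of $\hat G$ that contains a spanning tree of $K$ and is rooted in $V(K)$. For each target $t$, fix a face $\varphi_t$ of $\hat G$ incident with $t$.

For an oriented edge $e$, let $\omega(e)$ be the vector whose $t$-coordinate is the winding number of the fundamental cycle of $e$ around $\varphi_t$. For $e\in T_0$, let $\omega(e)=0$. Extend $\omega$ additively to walks. On a closed walk it gives the winding numbers of that walk.

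If two walks with the same ends differ in the $t$-coordinate of $\omega$, then $\varphi_t$ lies in a bounded face of their union. So $t$ lies on the union or in a bounded face of it, and every $r$–$t$ path meets the union.

Consider triples $(a,b,\lambda)$ with $a,b\in V$ and integer $0\le\lambda\le p(V)$.

- The triple is *rigid* if all $a$–$b$ walks in $G_K$ of price at most $\lambda$ have the same vector $\omega$.
- The triple is *anchored* if $(a',a,\lambda)$ is not rigid for some $a'$. Two walks witnessing this form a funnel ending at $a$.

Rigidity can be tested in polynomial time. Form the digraph on pairs (vertex, price used), join all copies of $b$ to a sink, and keep the arcs that lie on a walk from $(a,0)$ to the sink. The triple is rigid exactly when $\omega$ is a potential difference on these arcs. A graph search finds either the potential or two witnesses.

**Frames.** Fix a cheapest $a$–$b$ path $P_{ab}$ in $G_K$ whenever one exists. Let $q$ be a sufficiently large absolute constant. A *frame* consists of:

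- at most $q$ *items* $(a,b,\lambda,\sigma)$, where $\sigma=\pm1$;
- at most $q$ *marks*, each a vertex or a path $P_{ab}$, whose vertices we call *marked*;
- a vector $f$ that is a sum of at most $q$ terms. Each term is the all-ones vector $\mathbf 1$ or $\pm\omega(P)$, where $P$ is an edge of $\hat G$ or a subpath of some $P_{ab}$.

An item is an obligation to build an $a$–$b$ walk of price at most $\lambda$. A mark records vertices known to be reached. The following moves are allowed, and only Buy and Open have a cost.

- **Mark.** Delete a mark, or add a source or a marked vertex as a new mark.
- **Buy.** For a marked vertex $a$, add a mark $P_{ab}$. The cost is its price.
- **Open.** For a marked vertex $a$ and a rigid or anchored triple $(a,b,\lambda)$, add the items $(a,b,\lambda,+1)$ and $(a,b,\lambda,-1)$ and the mark $b$. The cost is $2\lambda$.
- **Split.** Replace $(a,b,\lambda,\sigma)$ by $(a,x,\lambda',\sigma)$ and $(x,b,\lambda-\lambda',\sigma)$, where $0\le\lambda'\le\lambda$, and add the mark $x$.
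- **Close.** If $ab$ is an arc of $G_K$ and $p(b)\le\lambda$, delete $(a,b,\lambda,\sigma)$ and add $\sigma\omega(ab)$ to $f$.
- **Divide.** Replace the frame by two frames. They partition its items, each keeps a subset of its marks, and their vectors sum to $f$.
- **Discard.** Delete a frame that has no items and in which every target $t$ with $f(t)>0$ is marked.

A *derivation* starts from the frame with no items, no marks and $f=\mathbf 1$. It ends when no frames remain.

**Lemma 5.** *There is a derivation with $O(n)$ moves and cost at most $6\,\mathrm{opt}(K)$.*

We obtain the derivation by drawing an optimal $K$-solution one longest path at a time. Each face of the drawing corresponds to a frame. When a face gets too many sides, we cut it with two shortest paths, each no more expensive than the path just drawn. Appendix A contains the full proof.

**Proof of Theorem 4.** There are polynomially many frames. A table indexed by a frame and a number of moves therefore finds a cheapest derivation within the move bound of Lemma 5. Let $z$ be its cost.

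The Split and Close moves applied to an item $(a,b,\lambda,\sigma)$ and its descendants spell out a directed $a$–$b$ walk. This walk has price at most $\lambda$ and passes through all the split vertices. So each Open move yields two walks $W^+$ and $W^-$.

Let $F_0$ consist of the vertices after the first on these walks and on the bought paths. Then $p(F_0)\le z$. Each walk or path starts at a previously marked vertex. By induction along the derivation, $F_0$ is rooted and every marked vertex is a source or lies in $F_0$.

Take as lenses the pairs $W^+,W^-$ of the anchored Open moves. The apex of such a lens is the head of an arc of $G_K$, so it is not a source and lies in $F_0$. This proves Properties 1 and 2.

The vectors of the discarded frames sum to

$$\mathbf 1+\sum_{\text{Open moves}}\bigl(\omega(W^+)-\omega(W^-)\bigr).$$

A target $t\notin F_0$ is never marked, so the $t$-coordinate of this sum is at most $0$. Hence some pair $W^+,W^-$ differs in its $t$-coordinate. Its triple is not rigid, so the pair is one of the lenses $K_i$. Since $t$ is not on $K_i$, it lies in $I(K_i)$. ∎

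## 3 Finding a Pocket That Pays for Its Fence

We first connect the dominant terminals of the lenses.

**Lemma 6.** *At the expense of the weaker bound $z\le7\,\mathrm{opt}(K)$, we may assume in Theorem 4 that $F_0\cup\{t_K\}$ contains the dominant terminal of every $K_i$ that has one.*

**Proof.** Connect each missing dominant terminal $t=t_{K_i}$ by a cheapest path in $G_K$ from $F_0$ or a source. Add the prices of these paths to $z$.

Let $C_t$ be the component of $\hat G-(F_0\cup V(K))$ containing $t$. Since $V(K_i)\subseteq F_0$, we have $C_t\subseteq I(K_i)$. Two dominant terminals in the same component would each lie in the other's pocket, so they would be equal. Thus the sets $C_t$ are disjoint.

An optimal $K$-solution contains a path from a source to $t$. After its last vertex that is a source or lies in $F_0$, this path stays in $C_t$. The added paths therefore have total price at most $\mathrm{opt}(K)$. ∎

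**Theorem 7.** *If there is an active terminal, we can find in polynomial time a fence $K$ and a $K$-solution $F$ with the following properties. Either $K$ is the root fence, or it is a lens whose pocket contains at least two active terminals. Buying $K$ and $F$ has total price at most $42\,\mathrm{opt}(K)$.*

**Proof.** Write $z(K)$ for the integer given by Lemma 6. The *children* of $K$ are its lenses $K_i$ that have at least one target. A child is *rich* if $z(K_i)\ge\lambda_i$.

Start with $K$ equal to the root fence, and explore its children, their children, and so on. On meeting a rich lens, make it the new $K$ and restart. By (1), there are at most $n$ restarts.

Until a rich lens is met, the $z$-values of the children of a node sum to at most half the $z$-value of that node. The $z$-values of all explored nodes thus sum to at most $2z(K)$. The lengths of the explored descendants of $K$ sum to at most $z(K)$. Each length is at least $1$, since $\lambda_i>z(K_i)\ge0$. So each exploration takes polynomial time.

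The last exploration ends without meeting a rich lens. Let $F$ be the union of the sets $F_0$ of its nodes. The set $F_0$ of a node, together with the node's dominant terminal, contains the sources of all its children. Each target of the node lies in $F_0$ or is a target of a child. By induction from the leaves, $F$ is a $K$-solution, and $p(F)\le2z(K)$.

The root fence has price $0$, and a rich lens can be bought for at most $4z(K)$. The total is at most $6z(K)\le42\,\mathrm{opt}(K)$. ∎

## 4 The Algorithm and the Acyclic Case

The algorithm maintains a set $B$ of *bought* vertices. Each active terminal $s$ also owns a vertex set $Z(s)$, its *territory*. A vertex in a territory is *buried*, and $U$ denotes the set of buried vertices.

The *roundtrip distance* of $v$ and $w$ is $d(v,w)+d(w,v)$, where $d$ is the least price of a directed walk in $G$. It is symmetric and satisfies the triangle inequality. A *ball* is a closed ball in this distance.

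> **Algorithm 1.** Initially $B=S\cup\{r\}$ and $p=c$. The active terminals are $S$, each with size $1$ and empty territory. For rounds $j=1,2,\dots$ do the following.
>
> 1. **Purchase.** Find $K$ and $F$ by Theorem 7, and let $I_j=I(K)$ and $t_j=t_K$. Buy $K$ and $F$, at total price $\beta_j$. Add the bought vertices to $B$ and set their prices to $0$.
> 2. **Choose a hub $u_j$.** If $K$ is the root fence, let $u_j=r$. Otherwise let $y$ be the apex. If $y$ lies in a territory $Z(s)$, let $u_j=s$, and if not, let $u_j=y$. If $u_j$ is not active, activate it with size $0$ and empty territory.
> 3. **Absorb.** Let $D_j$ be the set of unburied vertices of $I_j$ that $u_j$ does not reach in $B$. Deactivate every active $s\in I_j\setminus\{u_j\}$, adding its size and territory to those of $u_j$. Add $D_j$ to $Z(u_j)$.
> 4. **Waive.** Choose some balls centered at bought vertices, of total radius $\rho_j$. Set to $0$ the price of every vertex of $Z(u_j)$ that lies in one of them.
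>
> Stop after the round with the root fence, and complete the solution as in Section 4.2.

For DAGs we choose no balls. The choice for general digraphs is given in Section 5. The lemmas of this section hold for every choice.

Each round except the last decreases the number of active terminals, so there are at most $k$ rounds. We use the following notation.

- $B_j$, $U_j$, $p_j$ and $Z_j$ are the values of $B$, $U$, $p$ and $Z(u_j)$ after round $j$.
- $\mathrm{Reach}_j(v)$ is the set of vertices that $v$ reaches in $B_j$.
- $Q_j=\mathrm{Reach}_j(u_j)\cup\mathrm{Reach}_j(t_j)$.

### 4.1 Invariants

**Lemma 8.** *After each round $j$ the following hold.*

*(a) The territories are disjoint. The root and the active terminals are bought and unburied. Every active $s$ satisfies $N(Z(s))\subseteq\mathrm{Reach}_j(s)\setminus U_j$.*

*(b) The root reaches every active terminal in $T^*\cup B_j$.*

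**Proof.** Both statements hold initially. Assume that they hold before round $j$.

Every $v\notin U_{j-1}$ that is reachable from $V(K)$ in $B_j$ lies in $\mathrm{Reach}_j(u_j)$. This is clear for the root fence. For a lens, the apex $y$ reaches $v$ in $B_j$. If $u_j\ne y$, then the walk from $y$ to $v$ leaves the old territory of $u_j$, and (a) applies. Since $N(I_j)\subseteq V(K)$, we obtain:

$$\text{if }v\in\mathrm{Reach}_j(s)\setminus U_{j-1}\text{ and exactly one of }s,v\text{ lies in }I_j,\text{ then }v\in\mathrm{Reach}_j(u_j).\tag{2}$$

Since $F$ is a $K$-solution, we also obtain:

$$\text{every terminal of }I_j\text{ that is active before round }j\text{ lies in }Q_j.\tag{3}$$

Let $s\ne u_j$ be active and outside $I_j$. By (2), $N(Z(s))$ avoids $D_j$. So (a) persists for $s$.

For the hub, let $x\notin Z_j$ be adjacent to $w\in Z_j$. There are two cases.

- If $w\in D_j$, then $x$ is unburied by the previous paragraph. It lies in $V(K)$ or in $I_j\setminus D_j$, and hence in $\mathrm{Reach}_j(u_j)$.
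- Otherwise $w$ lies in the old territory of some $s$ with $s=u_j$ or $s\in I_j$. Then $x\in\mathrm{Reach}_j(s)\setminus U_{j-1}$, which suffices if $s=u_j$. If $x\in I_j$, then $x\notin D_j$ gives $x\in\mathrm{Reach}_j(u_j)$. In the remaining case (2) applies.

The rest of (a) is immediate.

For (b), only a newly activated apex needs an argument. By induction, $T^*\cup B_{j-1}$ contains a path from $r$ to each active terminal. One of these paths meets the funnel, and bought vertices lead from there to the apex. ∎

A path from $r$ to a vertex of $Z_j$ enters $Z_j$ for the last time from $N(Z_j)$. Therefore:

$$\text{if }r\text{ reaches }v\in Z_j\text{ in }T^*\cup B_j,\text{ then }u_j\text{ reaches }v\text{ in }\mathrm{Reach}_j(u_j)\cup\bigl((T^*\cup B_j)\cap Z_j\bigr).\tag{4}$$

### 4.2 Completing the solution

We cannot simply output $B$. Dominant terminals may still be unreached, and waived vertices have not been paid for. One spanning arborescence computation repairs both defects.

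Define the *cells* $Y_j=D_j\setminus\mathrm{Reach}_j(t_j)$. They are disjoint. Write $Y_{\le j}=Y_1\cup\dots\cup Y_j$, and let $X$ be the set of vertices in no cell.

Let $B^0$ be the set of vertices that entered $B$ while unburied. Only buried vertices are waived, so $c(B^0)\le\sum_j\beta_j$. Let $c'$ equal $0$ on $B^0$ and $c$ elsewhere.

**Lemma 9.**

*(a) $S\cup\{r\}\subseteq X$ and $Q_j\setminus U_{j-1}\subseteq X$. In particular, $u_j,t_j\in X$ and $Q_j\subseteq X\cup Y_{\le j-1}$.*

*(b) $N(Y_j)\subseteq Q_j\cap X$.*

*(c) $X\subseteq B^0$. The root reaches $X\cap U_j$ in $T^*\cup B_j$, and after the last round it reaches all of $X$ in $T^*\cup B$.*

**Proof.** (a) Between rounds, call a vertex *attached* if it is unburied and some active terminal reaches it in $B$. By (2) and (3), a vertex attached before round $j$ either stays attached or lies in $Q_j\setminus U_{j-1}$.

A vertex of $Q_j\setminus U_{j-1}$ either lies in $D_j\setminus Y_j\subseteq X$ or, by (2) and the definition of $D_j$, lies in $\mathrm{Reach}_j(u_j)$. In the latter case it is attached after round $j$. So neither an attached vertex nor a vertex of $Q_j\setminus U_{j-1}$ ever enters a cell. The terminals are attached initially, and $r$ is never buried.

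(b) Let $x\notin Y_j$ be adjacent to $v\in Y_j$. If $x$ lay in an old territory $Z(s)$, then $v\in\mathrm{Reach}_j(s)$. By (2) or (3) this would give $v\in Q_j$, a contradiction. So $x\notin U_{j-1}$. As $x$ lies in $V(K)$ or in $I_j\setminus Y_j$, it lies in $Q_j$. By (a), it lies in $X$.

(c) A vertex of $X$ buried in round $j$ lies in $\mathrm{Reach}_j(t_j)$. Thus it was bought before it was buried, and Lemma 8(b) shows that $r$ reaches it in $T^*\cup B_j$. A vertex that is never buried is reached by $r$ in the final set $B$. ∎

A *link* is a directed walk between two vertices of $X$. We view it as an arc whose cost is the $c'$-cost of the walk. The algorithm computes a cheapest $r$-arborescence of links that spans $X$, using shortest paths and Edmonds' algorithm [13]. It outputs $B^0$ together with the vertices of these links. The output is feasible by Lemma 9.

**Lemma 10.** *The output costs at most $2\,\mathrm{OPT}+3\sum_j\beta_j+4\sum_j\rho_j$.*

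**Proof.** We undo the rounds in reverse order. At stage $j$ we maintain a set $W\subseteq Y_{\le j}$ and a set $L$ of links such that $r$ reaches all of $X$ in

$$H=G\bigl[X\cup\bigl((T^*\cup B_j\cup W)\cap Y_{\le j}\bigr)\bigr]+L.$$

We track the potential $p_j(W)+c'(L)/2$. For the last round, Lemma 9(c) lets us take $W=L=\emptyset$. Let $\tilde p$ denote the prices just before the Waive step of round $j$.

**Undoing the waiver.** Take a simple $r$–$u_j$ path in $H$ and scan it from $r$. On reaching a vertex $a$ in one of the balls, let $b$ be the last vertex of the path in that ball. Replace the part from $a$ to $b$ by a cheapest walk through the center $x$, and resume after $b$.

Each ball is used at most once. Since $\tilde p(x)=0$, we have $\tilde p(a)\le d(x,a)$. So the detour, including $a$, has $\tilde p$-price at most twice the radius.

Remove from $W$ the vertices waived in round $j$, and then add the detour vertices that lie in $Y_{\le j}$. By Lemma 9(b), each maximal stretch of a detour inside a later cell lies between two vertices of $X$. Add this stretch to $L$ as a link. Its inner vertices are not yet buried, so $c'\le\tilde p$ on them. The potential, now measured with $\tilde p$, has grown by at most $2\rho_j$.

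The root still reaches $u_j$. By Lemma 8(a), Lemma 9 and (4), it then reaches $N(Z_j)$ and $X\cap Z_j$. For any other vertex of $X$, consider its old path from $r$. The path survives if it avoids $Z_j$. Otherwise it leaves $Z_j$ for the last time either into $N(Z_j)$ or by a link from $X\cap Z_j$, and the rest of it survives.

**Removing the cell.** Take simple paths in $H$ from $r$ to $u_j$ and to $t_j$. Turn their maximal stretches inside $Y_j$ into links, and delete $Y_j$ from $H$ and from $W$. The root still reaches $u_j$ and $t_j$. It therefore reaches $Q_j\supseteq N(Y_j)$, and hence all of $X$.

The vertices of $Y_j$ were unburied before round $j$, so the new links cost at most $2c(T^*\cap Y_j)+2\tilde p(W\cap Y_j)$. The potential grows by at most $c(T^*\cap Y_j)$.

**Undoing the purchase.** Add $(B_j\setminus B_{j-1})\cap Y_{\le j-1}$ to $W$, and measure $W$ with $p_{j-1}$. The potential grows by at most $\beta_j$, and we are at stage $j-1$.

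At stage $0$ we have $H=G[X]+L$ and

$$c'(L)\le2\Bigl(\mathrm{OPT}+\sum_j\beta_j+2\sum_j\rho_j\Bigr).$$

The arcs of $G[X]$ are links of cost $0$, so this bounds the cost of the arborescence. Adding $c(B^0)$ proves the lemma. ∎

### 4.3 The price of a round

Let $A_j=(T^*\cap I_j)\setminus(U_{j-1}\cup B_{j-1})$. Every vertex of $A_j$ is bought or buried in round $j$, so these sets are disjoint. Let $\Gamma_j=B_j\cup(T^*\cap Z_j)$.

**Lemma 11.** *For each round $j$ there is a set $\Pi_j\subseteq T^*$ such that*

$$\beta_j\le42\bigl(c(A_j)+p_{j-1}(\Pi_j)\bigr).$$

*Each $v\in\Pi_j$ lies, before round $j$, in the territory of a target $s$ of that round, and $v$ reaches $s$ in $\Gamma_j$.*

**Proof.** Start with $A=(T^*\cup B_{j-1})\cap I_j$. By Lemma 8(b), the sources reach all targets through $A$. While this property can be preserved, delete from $A$ a vertex of $U_{j-1}\setminus B_{j-1}$. Let $\Pi_j$ be the set of such vertices that remain. Then $\mathrm{opt}(K)\le c(A_j)+p_{j-1}(\Pi_j)$, and Theorem 7 gives the inequality.

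Let $v\in\Pi_j$ lie in $Z(s)$. Some target is unreachable without $v$. After $v$, a simple path to this target leaves $Z(s)$ at a vertex $x\in N(Z(s))\cap I_j$. So $x$ is also unreachable without $v$.

By Lemma 8(a), there is a path from $s$ to $x$ in $B_{j-1}$, and it avoids $v$. If this path contained a source, its part after the last source would reach $x$ without $v$. So it contains no source, and thus lies in $I_j\setminus\{t_j\}$. Hence $s$ is a target, and $s$ too is unreachable without $v$.

It follows that $v$ reaches $s$ in $A$. Finally, $A\subseteq B_{j-1}\cup A_j\cup\Pi_j\subseteq\Gamma_j$. ∎

**Proof of Theorem 2.** Suppose that $v\in\Pi_j$ lies in $Z(s)$. The path from $r$ to $v$ in $T^*$ passes through $N(Z(s))$, so $s$ reaches $v$ in $G$. By Lemma 11, $v$ reaches $s$. Since $v\ne s$, this is impossible in a DAG.

Thus every $\Pi_j$ is empty and $\sum_j\beta_j\le42\,\mathrm{OPT}$. Lemma 10 with $\rho_j=0$ bounds the output by $128\,\mathrm{OPT}$. The initial rounding adds $\varepsilon\,\mathrm{OPT}$. ∎

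## 5 General Planar Digraphs via Roundtrip Balls

We now choose the balls so as to limit repeated charges to the sets $\Pi_j$.

**The tree of rounds.** The *parent* of round $j$ is the first later round in which $u_j$ is the hub or is deactivated. This defines a tree rooted at the last round. The sets $Z_j$ and $\Gamma_j$ grow toward the root. For a fixed buried vertex $v$, the rounds $j$ with $v\in Z_j$ form a path to the root.

The *level* $\ell(j)$ is the floor of $\log_2$ of the size of $u_j$ after round $j$. Levels lie between $0$ and $\log_2k$ and do not decrease toward the root. Let $h=O(\log\log k)$ be the least integer with $2^h>\log_2k$.

**Lemma 12.** *If $v\in\Pi_j\cap\Pi_{j'}$ and $j<j'$, then $j'$ is an ancestor of $j$ and $\ell(j')>\ell(j)$. Moreover, $v$ and $u_j$ reach each other in $\Gamma_{j'}$.*

**Proof.** Since $v\in Z_j\cap Z_{j'}$, round $j'$ is an ancestor of $j$. Let $s$ own $v$ just before round $j'$. Then $s$ is the hub of the child of $j'$ on the path from $j$. It is a target in round $j'$, so it is no larger than $t_{j'}$. The size of $u_{j'}$ is therefore at least twice that of $s$, and $\ell(j')>\ell(j)$.

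By (4), $u_j$ reaches $v$ in $\Gamma_j$. By Lemma 11, $v$ reaches $s$ in $\Gamma_{j'}$. It remains to get from $s$ to $u_j$.

For any round $g$, the hub of a child of $g$ lies in $\mathrm{Reach}_g(u_g)$ or in $D_g$. In either case $u_g$ reaches it in $\Gamma_g$, in the second case by Lemma 8(b) and (4). Descending the tree, we conclude that $s$ reaches $u_j$ in $\Gamma_{j'}$. ∎

For $0\le i\le h$, an *$i$-block* is a maximal connected set of rounds on which $\lfloor\ell(j)/2^i\rfloor$ is constant. Its *top* is its last round. Each $i$-block with $i<h$ lies in an $(i+1)$-block, and there is a single $h$-block.

**The Waive step.** In round $g$, let $\mathcal J_g$ be the union of all blocks whose top is a child of $g$. This set is known once $\ell(g)$ is known. The *weight* of a vertex set $C$ is the sum of $\beta_j$ over the rounds $j\in\mathcal J_g$ with $u_j\in C$.

Call a ball *dense* if its center is the hub of a round in $\mathcal J_g$ and its radius is an integer at most twice its weight. Scan the dense balls in non-increasing order of radius, keeping each one that is disjoint from those already kept. The Waive step uses the kept balls with their radii tripled.

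**Lemma 13.**

*(a) $\sum_g\rho_g\le6h\sum_j\beta_j$.*

*(b) Suppose that $G[C]$ is strongly connected and contains the hub of a round in $\mathcal J_g$. Suppose also that, at the Waive step of round $g$, the price of $C$ is at most its weight. Then $p_g=0$ on $C\cap Z_g$.*

**Proof.** The kept balls are disjoint, so $\rho_g\le6\sum_{j\in\mathcal J_g}\beta_j$. Each round lies in at most $h$ of the sets $\mathcal J_g$. This gives (a).

For (b), the ball of radius $2p(C)$ around that hub contains $C$, so it is dense. It meets a kept ball of at least the same radius, and is therefore contained in the tripled version of that ball. ∎

**Lemma 14.** $\sum_j\beta_j=O(h)\cdot\mathrm{OPT}$.

**Proof.** An *$i$-cluster* consists of an $i$-block, with top $g$, and a strong component $C$ of $G[\Gamma_g]$ that contains a hub of the block. Its *members* are the rounds $j$ of the block with $u_j\in C$. Each round is a member of one $i$-cluster for each $i$, and these clusters are nested.

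The cluster is *heavy* if the values $\beta_j$ of its members sum to at least $p_g(C)$, and *light* otherwise. Every vertex of $C$ with positive price $p_g$ lies in $T^*\cap Z_g$. Prices never increase, so Lemma 13(b) gives:

$$\text{if the cluster is heavy and }g\text{ has a parent }g',\text{ then }p_{g'}=0\text{ on }C.\tag{5}$$

**Rounds with a light cluster.** Charge each such round to its light cluster of largest index $i$. A charged cluster receives less than $p_g(C)$ in total.

Fix $v\in T^*$ and $i<h$. Consider the first charged $i$-cluster in which $v$ has positive price. The enclosing $(i+1)$-cluster is heavy and contains $v$. By (5), $v$ has price $0$ once the path of rounds with $v\in Z_j$ has left the enclosing $(i+1)$-block. Within that block, the path meets at most two $i$-blocks.

So $v$ contributes to at most two charged clusters for each $i<h$, and to at most one for $i=h$. These rounds have total price at most $(2h+1)\,\mathrm{OPT}$.

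**Rounds with only heavy clusters.** Fix $v$, and let $j_1<\dots<j_m$ be the rounds $j$ of this kind with $v\in\Pi_j$ and $p_{j-1}(v)>0$. By Lemma 12, they lie on one path and their levels strictly increase. We claim that $m\le h+2$.

For $a\le m-2$, let $i_a\ge1$ be the least index such that $j_a$ and $j_{a+1}$ share an $i_a$-block. By Lemma 12, the $i_a$-cluster of $j_a$ contains $v$, and this cluster is heavy. By (5), $j_m$ is no later than the parent of the block's top, if that parent exists. Hence $j_{m-1}$ lies in the block.

By the minimality of $i_a$, the level of $j_{a+1}$ is in the upper half of the block's range of levels. So $j_{a+1},\dots,j_{m-1}$ share an $(i_a-1)$-block. This gives $h\ge i_1>\dots>i_{m-2}\ge1$, and the claim follows.

By Lemma 11 and the disjointness of the sets $A_j$, these rounds have total price at most $42(h+3)\,\mathrm{OPT}$. ∎

**Proof of Theorem 1.** All steps take polynomial time. By Lemmas 10, 13(a) and 14, the output costs at most

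$$2\,\mathrm{OPT}+(3+24h)\sum_j\beta_j=O(h^2)\cdot\mathrm{OPT}=O((\log\log k)^2)\cdot\mathrm{OPT}.\qquad∎$$

## 6 Multi-Rooted Instances

We join the roots through a shortest path forest, as in the multi-rooted separator of [14].

**Proof of Theorem 3.** Guess the largest distance from the set of roots to a vertex of an optimal solution. It is at most $\mathrm{OPT}$. Delete all farther vertices, take a shortest path forest from the roots, and triangulate the remaining graph.

Choose $R-1$ edges of the triangulation that connect the $R$ trees, and buy the forest paths to their endpoints. This costs at most $2(R-1)\,\mathrm{OPT}$.

The roots and the bought vertices form a connected set in the triangulation. Merge them into one root of cost $0$, and delete the arcs entering it. This preserves planarity and acyclicity, and it does not increase the optimum. Now apply Theorem 1 or Theorem 2. ∎

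## A Proof of Lemma 5 (Existence of a Cheap Derivation)

Fix an optimal $K$-solution $F$, and a branching in $G_K$ that is rooted at the sources and spans $F$. A vertex is *live* if it is a source or lies in $F$. We grow a connected subgraph $M$ of $\hat G$ until $M=\hat G$, keeping one frame for each face of $M$. We view faces on the sphere, where each is an open disk.

### A.1 Faces and frames

Traverse the boundary walk of a face $\Phi$ with $\Phi$ on the left. An occurrence of a vertex on this walk is a *corner*. The walk is cut into *sides* of two kinds.

- An *open* side is a directed path of the branching, traversed forward or backward. The frame has one item for it, with the same ends, a budget at least its price, and the sign of the traversal. Both ends are marked.
- A *fixed* side is an edge, a walk in $T_0$, or a subpath of some $P_{ab}$, in either direction. At most two marks cover its live vertices that are not sources.

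The frame has no other items, and we delete unneeded marks. Its vector $f$ is the sum of $\omega$ over the fixed sides, plus $\mathbf 1$ if $\Phi$ contains the outer face of $\hat G$.

Between steps, every face has at most $50$ sides, and a step adds $O(1)$ sides. Hence a constant $q$ suffices.

Cutting a side at a corner is free. It takes a Split for an open side and no move for a fixed side. So any live boundary vertex can be marked at no cost, at the expense of at most one more side.

### A.2 Drawing a path

**Claim 15.** *Let $Q$ be a directed path of the branching, of price $\lambda$, whose first vertex is marked. At cost at most $4\lambda$ we can cut $Q$ into at most three pieces and equip the frame so that each piece serves as a side in both directions.*

**Proof.** Let $Q$ run from $a$ to $b$. If $(a,b,\lambda)$ is rigid, open it.

Otherwise let $y$ be the first vertex after $a$ such that the prefix ending at $y$, with its price as budget, gives a non-rigid triple. Let $x$ precede $y$ on $Q$. We make three moves.

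1. If $x\ne a$, open the rigid triple of the prefix ending at $x$.
2. Buy $P_{xy}$, at cost at most $p(y)$. This marks $y$, and the edge $xy$ becomes a fixed side.
3. If $y\ne b$, open $(y,b,\lambda)$. This triple is anchored because $(a,y,\lambda)$ is not rigid.

The first two moves cost at most $2\lambda$ together, and the third costs $2\lambda$. The two traversals of $xy$ cancel in $f$. ∎

### A.3 Cutting a face

Suppose that $M$ contains all sources. The *depth* of a live vertex is the price of the branching path to it from its nearest ancestor in $M$. Depths do not increase as $M$ grows.

**Claim 16.** *Suppose that $\Phi$ has $s$ sides, where $50<s\le57$, and that every live vertex inside $\Phi$ has depth at most $\lambda$. At cost at most $2\lambda$ we can divide $\Phi$ into two faces with at most $50$ sides each.*

**Proof.** View $\Phi$ as a triangulated disk whose boundary vertices are its corners. Give each interior vertex an *escape path*, as follows.

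1. Follow $T_0$ toward its root, up to the first vertex $x$ that is live or lies in $M$.
2. If $x\notin M$, let $a$ be its nearest ancestor in $M$, and follow $P_{ax}$ backward until it first meets $M$.

In the second case, $a$ is a live vertex on the boundary of $\Phi$, and $P_{ax}$ has price at most $\lambda$. Each escape path ends at a corner. The escape path of a corner is trivial.

Split the sides into three consecutive groups of $\lfloor s/3\rfloor$ or $\lceil s/3\rceil$ sides. Color each corner by the group of the boundary edge leaving it. Color each interior vertex like the end of its escape path. By Sperner's lemma, some triangle receives all three colors.

The three escape paths of this triangle cut the boundary into three arcs. Each arc has edges from at most $2\lceil s/3\rceil$ sides, and some arc has edges from at least $s/3$ sides. Both that arc and its complement then have edges from at most $2s/3+2$ sides.

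Join the two ends of this arc through their escape paths and one edge of the triangle. This edge is not a boundary edge, since $2s/3+2<s-1$. The resulting walk consists of at most five simple paths. It therefore contains a simple path across the disk made of at most five of their subpaths.

Mark the starts of the at most two paths $P_{ax}$ involved, and buy these paths. Add the crossing path to $M$, with its pieces as fixed sides. A piece of a bought path is covered by that mark. Any other piece has live vertices only at its ends, and each of these is a corner or lies on a bought path. So the required marks are available.

The new sides are traversed in opposite directions by the two new faces. Their vectors therefore sum to $f$, and a Divide move applies. Each new face has at most $(2s/3+2)+2+5\le47$ sides, where the middle term accounts for marking the two starts. ∎

### A.4 The derivation

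**Initialization.** Let $M$ be the part of $T_0$ that spans $V(K)$. Its only face has one fixed side, on which $\omega$ vanishes. So this face corresponds to the initial frame.

We next attach $t_K$. On the $T_0$-path from $t_K$ to the root, let $x'$ be the last vertex in the branching tree of $t_K$, and let $x$ be the next live vertex. Add three paths to $M$:

- the branching path from $V(K)$ to $x$;
- the $T_0$-path from $x$ to $x'$;
- the branching path from $t_K$ to $x'$.

The first and third start at sources and are handled by Claim 15. The second is a fixed side with no live inner vertex. Now $M$ is a tree containing all sources, and its face has fewer than $50$ sides.

**Main step.** Let $\Phi$ be a face of $M$ that is not a face of $\hat G$.

If $\Phi$ contains a live vertex, take one of largest depth $\lambda$. Add to $M$ the branching path to it from its nearest ancestor in $M$, using Claim 15. This adds at most seven sides. Apply Claim 16 if there are now more than $50$. The step costs at most $6\lambda$.

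If $\Phi$ contains no live vertex, add an edge inside $\Phi$ that has an end in $M$. Make it a fixed side and mark its live ends. Use a Divide move if it splits the face. Each resulting face has at most three more sides than $\Phi$ had. If necessary, apply Claim 16 with $\lambda=0$.

**Final step.** Let $\Phi$ be a face of $\hat G$. Split its open sides into arcs and close them. Then $f(t)=1$ if $\varphi_t=\Phi$, and $f(t)=0$ otherwise. In the first case $t$ is a live corner of $\Phi$, so it can be marked. Discard the frame.

**Cost and length.** Each main step adds an edge to $M$, and every step uses $O(1)$ moves. So the derivation has $O(n)$ moves. Its cost is at most six times the total price of the branching paths drawn. Each vertex of $F$ contributes to the price of at most one of these paths. The cost is therefore at most $6p(F)=6\,\mathrm{opt}(K)$. ∎
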